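# The kinetic limit of the weakly interacting Fermi gas at equilibrium, for all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattice fermions with a pair interaction of strength $\lambda$, in thermal equilibrium, at times $t/\lambda^2$. Madsen, Nam, Spohn and Tran proved that the two-point time correlation is damped at the rate predicted by kinetic theory, for $d\ge4$ and small $|t|$. We prove this for all $t$ and under weaker hypotheses, which cover nearest-neighbour hopping in $d=3$ with any exponentially decaying potential. We also prove, for all $t$, that the covariance of the phase-space density fluctuations is governed by the full linearized Boltzmann–Nordheim equation.

## 1. Results

### 1.1 The model

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and $\hat f(k)=\sum_xe^{-ik\cdot x}f(x)$. Integrals over tori, and over fibres $\{k_1+\dots+k_n=q\}$, use normalized Haar measure.

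Let $\omega$ and $\hat V$ be real, even and real-analytic on $\mathbb T^d$. The chemical potential is included in $\omega$. On the periodic box $(\mathbb Z/L\mathbb Z)^d$, with periodized kernels, let
$$H_L=\sum_{x,y}\check\omega(x-y)a_x^*a_y+\frac\lambda2\sum_{x,y}V(x-y)a_x^*a_y^*a_ya_x .$$
The value $V(0)$ is irrelevant, and we set it to $0$. Fix $\beta>0$ and let $\rho_L$ be the Gibbs state. For $k$ in the dual lattice $\Lambda_L^*\subset\mathbb T^d$ put
$$\Gamma_L(k,t)=L^{-d}\rho_L\big(\hat a(k)^*e^{itH_L}\hat a(k)e^{-itH_L}\big).$$
The Hartree–Fock dispersion relation is
$$\omega^\lambda_L(k)=\omega(k)+\lambda L^{-d}\sum_{k'\in\Lambda_L^*}\Gamma_L(k',0)\big(\hat V(0)-\hat V(k-k')\big).$$

A *limit state* $\rho$ is a weak-$*$ limit point of $\rho_L$ as $L\to\infty$ at fixed $\lambda$. Along the corresponding subsequence, $\omega_L^\lambda$ converges uniformly to an even function $\omega^\lambda$, and $\omega^\lambda-\omega=O(\lambda)$ in every $C^m$. Set
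$$p_t(x)=\int e^{ik\cdot x-it\omega^\lambda(k)}dk,\qquad \Phi_t^\pm(q)=\int e^{-it(\omega^\lambda(k)\pm\omega^\lambda(k-q))}dk .$$
We need only the following hypothesis.

**Hypothesis (D).** There are $\gamma\in(0,\frac18]$ and $C$ such that, for all small $\lambda\ge0$, all limit states and all $|t|\le\lambda^{-5/2}$,
$$\|p_t\|_{\ell^3}^3\le C\langle t\rangle^{-1-\gamma},\qquad \|\Phi^\pm_t\|_{L^{2+2\gamma}}\le C\langle t\rangle^{-1}.$$

**Proposition 1.** (D) holds in each of the following cases.

(a) $d\ge3$, $\omega(k)=c-\sum_j\cos k_j$, and $V$, $\beta$, $c$ are arbitrary.

(b) $d\ge4$, and assumptions (DR2) and (DR3) of [MNST] hold.

Let $n_\beta(e)=(1+\exp(\beta e))^{-1}$, $W=n_\beta\circ\omega$ and $\widetilde W=1-W$. With $k_4=k_1+k_2-k_3$ and $f_j=f(k_j)$, write
$$\Omega=\omega_1+\omega_2-\omega_3-\omega_4,\qquad U=\hat V(k_2-k_3)-\hat V(k_2-k_4),\qquad M_1=\widetilde W_2W_3W_4+W_2\widetilde W_3\widetilde W_4 .$$
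The complex damping rate and the linearized collision operator are
$$\nu(k_1)=\frac12\int_0^\infty ds\int U^2M_1e^{is\Omega}\,dk_2dk_3,\tag{1}$$
$$(\mathsf Lf)(k_1)=\pi\int\delta(\Omega)\,U^2M_1\,(f_1+f_2-f_3-f_4)\,dk_2dk_3 .\tag{2}$$
We check in §2.2 that $\nu=\nu_1+i\nu_2$ is continuous with $\nu_1\ge0$, and that $\mathsf L$ is bounded and nonnegative on $L^2(W\widetilde W\,dk)$.

Formula (1) is the rate of [MNST], symmetrized in $k_3,k_4$. The overall minus sign printed in their definition is a misprint, as their formula for $\operatorname{Re}\nu$ shows.

**Theorem A.** Assume (D). For every $T<\infty$,
$$\lim_{\lambda\to0}\ \limsup_{L\to\infty}\ \sup_{k\in\Lambda_L^*}\ \sup_{|t|\le T}\Big|e^{i\omega_L^\lambda(k)t/\lambda^2}\,\Gamma_L(k,t/\lambda^2)-W(k)e^{-\nu_1(k)|t|-i\nu_2(k)t}\Big|=0 .$$

For the second theorem, choose a limit state $\rho$ for each $\lambda$, and let $\tau_t$ be the infinite-volume dynamics. Choose a length $\ell=\ell(\lambda)$ with $(\lambda^2\ell)^{-1}\to\varsigma\in[0,\infty)$. The kinetic scaling is $\varsigma=1$, and $\varsigma=0$ is the spatially homogeneous case. For a Schwartz function $\varphi$ on $\mathbb R^d\times\mathbb T^d$ define the fluctuation field
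$$\Xi(\varphi)=\ell^{-d/2}\sum_{x,y}\Big(\int e^{ik\cdot(x-y)}\varphi(y/\ell,k)\,dk\Big)\big(a_x^*a_y-\rho(a_x^*a_y)\big).$$
The operator $\mathsf B=\varsigma\nabla\omega\cdot\nabla_x-\mathsf L$ generates a contraction semigroup on $\mathfrak K=L^2(\mathbb R^d\times\mathbb T^d,\,W\widetilde W\,dx\,dk)$.

**Theorem B.** Assume (D). For Schwartz functions $\varphi',\varphi$, uniformly for $t$ in compact subsets of $[0,\infty)$,
$$\lim_{\lambda\to0}\rho\big(\Xi(\varphi')^*\,\tau_{t/\lambda^2}\Xi(\varphi)\big)=\langle\varphi',e^{t\mathsf B}\varphi\rangle_{\mathfrak K}.$$

The adjoint evolution is $\partial_tf+\varsigma\nabla\omega\cdot\nabla_xf=-\mathsf Lf$. This is the Boltzmann–Nordheim equation for $W+W\widetilde Wf$, linearized in $f$.

### 1.2 Previous results and what is new

The best previous result is the main theorem of Madsen, Nam, Spohn and Tran [MNST]. It confirms a prediction of Lukkarinen and Spohn [LS09], using the method those authors developed for the discrete nonlinear Schrödinger equation [LS11]. It gives the limit in Theorem A for $|t|<t_0$ and $d\ge4$. It assumes $V\ge0$, two dispersive bounds (DR2) and (DR3), and a crossing bound (DR4). These bounds are verified there for nearest-neighbour hopping with a nearest-neighbour potential.

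Earlier results on the quantum problem are term-by-term [HL], conditional [ESY], or in other scaling regimes [CC]. Long kinetic times have been reached for classical systems: for hard spheres at equilibrium [BGSS] and away from it [DHM], and for waves [DH].

The new results are as follows.

1. The short-time restriction is removed. This problem is left open in [MNST].
2. Dimension three is covered. For nearest-neighbour hopping in $d\ge3$, both theorems hold unconditionally, for every potential as above.
3. The crossing hypothesis (DR4) and the sign condition on $V$ are not needed.
4. Theorem B derives the whole linearized equation, including the gain terms and transport. Density time correlations were singled out in [LS09] as considerably harder than the two-point function. To our knowledge their kinetic limit was not known even for short times.

We do not give a rate of convergence, and we do not treat the nonlinear equation far from equilibrium.

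### 1.3 Method

Equilibrium correlations are positive definite in time. It is therefore enough to find the limit of their Laplace transforms for large real $\zeta$.

We write the generator in terms of Wick polynomials and solve the resolvent equation approximately by a damped branching process. Detailed balance shows that the weight of the $j$-th generation is $O(j^{-c\zeta})$. For large $\zeta$ this polynomial decay suffices. It replaces the geometric convergence that forces short times in [LS11, MNST].

We use several known ideas. Wick polynomials of non-Gaussian states were brought to kinetic theory in [LM]; see [LP] for operators. Truncated and approximate solutions of generator equations on Fock space are used for stochastic dynamics in [LQSY, CGT]. Our artificial damping of high generations is a stationary version of the partial time integration of [EY, LS11]. Case 3d of Lemma 6 is a smoothing estimate in the sense of Kato [K].

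## 2. Preliminaries

### 2.1 Gibbs states

We use two published results. Write $\phi_{x,+}=a_x^*$ and $\phi_{x,-}=a_x$.

*Clustering* [S, Theorem 1 and the remarks after it]. For small $\lambda$, the truncated correlations of order $m\ge4$ are totally antisymmetric and satisfy, uniformly in $L$,
$$\sum_{x_2,\dots,x_m}\big|\rho_L^T(\phi_{0,\sigma_1},\phi_{x_2,\sigma_2},\dots,\phi_{x_m,\sigma_m})\big|\le\lambda C^mm!\,.\tag{3}$$
By Fatou's lemma, (3) also holds for limit states.

*Locality* (the Lieb–Robinson bound and its standard consequences; see [NSY]). Uniformly in $L$, $\|\{a_0^*,a_x(t)\}\|\le Ce^{C|t|-c|x|}$. The finite-volume evolutions of local observables converge in norm to a strongly continuous group $\tau_t$, whose generator acts on them as $i[H,\cdot]$.

Limit states are thus invariant under $\tau_t$. They are also invariant under translations, gauge transformations and $x\mapsto-x$.

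**Lemma 2.** Let $\rho_L\to\rho$ along a subsequence. There is a continuous function $\Gamma(k,t)$, even in $k$, with $\rho(a_0^*\tau_ta_x)=\int e^{ik\cdot x}\Gamma(k,t)dk$. Moreover $\Gamma_L(k_L,t_L)\to\Gamma(k,t)$ whenever $(k_L,t_L)\to(k,t)$. Uniformly in $k$,
$$W^\lambda(k):=\Gamma(k,0)=n_\beta(\omega^\lambda(k))+O(\lambda^2).\tag{4}$$

*Proof.* Expanding in eigenvectors of $H_L$ gives probability measures $\mu_{L,k}$ with
$$\sum_xe^{-ik\cdot x}\rho_L(\{a_0^*,a_x(t)\})=\int e^{-ity}d\mu_{L,k}(y),\qquad\Gamma_L(k,t)=\int e^{-ity}n_\beta(y)\,d\mu_{L,k}(y).$$
By locality, if $k_L\to k$ then the first sum converges to a jointly continuous function of $(k,t)$. By Lévy's theorem $\mu_{L,k_L}\to\mu_k$ weakly, and $\mu_k$ is weakly continuous in $k$. This gives the continuity and convergence statements. The Fourier formula follows by taking limits of Riemann sums.

The equation of motion is $i\dot a_x=(\check\omega*a)_x+\lambda j_x$, where $j_x=\sum_yV(x-y)a_y^*a_ya_x$. It shows that $\mu_{L,k}$ has mean $\omega_L^\lambda(k)$, and that its second moment about $\omega(k)$ is at most $\lambda^2\sum_x\|\{j_0^*,j_x\}\|\le C\lambda^2$. A Taylor expansion of $n_\beta$ about the mean gives (4). ∎

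### 2.2 Consequences of (D)

Let $\mathbb A$ be the Wiener algebra: $\|\chi\|_{\mathbb A}$ is the $\ell^1$ norm of the Fourier coefficients of $\chi$. Given momenta $k_i$ and signs $\sigma_i$, put $E_I=\sum_{i\in I}\sigma_i\omega^\lambda(k_i)$.

For $|t|>\lambda^{-5/2}$ we have $\lambda^2|t|\ge|t|^{1/5}$. Hence the bounds (D) hold for all $t$ with an extra factor $e^{\lambda^2|t|}$. For $J=\{1,2,3\}$, expand $\chi$ in its Fourier series and use Hölder's inequality in position space:
$$\Big|\int_{k_1+k_2+k_3=q}\chi\,e^{itE_J}\Big|\le\|\chi\|_{\mathbb A}\|p_t\|_3^3\le C\|\chi\|_{\mathbb A}\langle t\rangle^{-1-\gamma}e^{\lambda^2|t|}.\tag{5}$$
Since $2\eta/(y^2+\eta^2)=\int e^{ity-\eta|t|}dt$, it follows that
$$\sup_{q,y}\int_{k_1+k_2+k_3=q}\frac1{(E_J-y)^2+\eta^2}\le\frac C\eta\qquad(\eta\ge2\lambda^2).\tag{6}$$

Take $\lambda=0$ in (5). Then $\nu$ is continuous. Also, $\pi^{-1}\eta(\Omega^2+\eta^2)^{-1}dk_2dk_3$ converges weakly as $\eta\downarrow0$ to a positive measure $\delta(\Omega)dk_2dk_3$. This measure is supported on $\{\Omega=0\}$, and its mass is bounded uniformly in $k_1$. In particular $\nu_1\ge0$.

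On $\{\Omega=0\}$ we have $W_1\widetilde W_1M_1=\widetilde W_1\widetilde W_2W_3W_4=W_1W_2\widetilde W_3\widetilde W_4$. By symmetry,
$$\int W\widetilde W\,\bar f\,\mathsf Lf\,dk=\frac\pi4\int\delta(\Omega)U^2\widetilde W_1\widetilde W_2W_3W_4\,|f_1+f_2-f_3-f_4|^2\in[0,C\|f\|_2^2].$$
This proves the assertions about $\mathsf L$.

For pairs of momenta define
$$R(y)=\frac1{|y|+\lambda^2},\qquad Y(q)=1+\max_{\sigma_1,\sigma_2}\sup_{y}\int_{k_1+k_2=q}R(E_{\{1,2\}}-y).$$
The Lorentzian formula shows that the part of this fibre where $|E_{\{1,2\}}-y|\le\lambda^2$ has measure at most $C\lambda^2\sum_\pm\int e^{-2\lambda^2|t|}|\Phi^\pm_t(q)|dt$. Cover the range of $E_{\{1,2\}}$ by $O(\lambda^{-2})$ intervals of length $\lambda^2$. This gives
$$Y(q)\le1+C|\log\lambda|\sum_\pm\int e^{-2\lambda^2|t|}|\Phi_t^\pm(q)|\,dt .$$
By (D) and Minkowski's inequality,
$$\|Y\|_2\le\Lambda:=\|Y\|_{2+2\gamma}^{1+\gamma}\le C|\log\lambda|^3 .\tag{7}$$

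### 2.3 Large Laplace parameters suffice

**Lemma 3.** Let $c_j$ be continuous positive definite functions on $\mathbb R$, and let $c$ be bounded and continuous on $[0,\infty)$. Suppose that $c_j(0)\to c(0)$, and that $\int_0^\infty e^{-\zeta t}c_j\,dt\to\int_0^\infty e^{-\zeta t}c\,dt$ for all real $\zeta\ge\zeta_0$. Then $c_j\to c$ uniformly on compact subsets of $[0,\infty)$.

*Proof.* Write $c_j(t)=\int e^{ity}d\mu_j(y)$, and let $\mu$ be a vague limit point of the $\mu_j$. Since $(\zeta-iy)^{-1}$ vanishes at infinity, $\int e^{ity}d\mu$ and $c$ have the same Laplace transform for $\zeta\ge\zeta_0$. So they agree on $[0,\infty)$. At $t=0$ this says that no mass is lost. Hence $\mu_j\to\mu$ weakly, and the Fourier transforms converge locally uniformly. ∎

## 3. The generator in Wick coordinates

Let $\mathbb X=\mathbb Z^d\times\{\pm\}$. For $\alpha=(x,\sigma)$ put $\bar\alpha=(x,-\sigma)$. Let $\theta_\alpha$ be Grassmann generators and $\partial_\alpha$ the left derivatives.

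Let $\mathcal F_n$ be the space of antisymmetric $F\in\ell^2(\mathbb X^n)$. We identify $F$ with $(n!)^{-1/2}\sum F(\alpha_1,\dots,\alpha_n)\theta_{\alpha_1}\cdots\theta_{\alpha_n}$, so that $\partial_\alpha=\theta_\alpha^*$. Let $\mathcal F$ be the algebraic direct sum of the $\mathcal F_n$.

After Fourier transformation, $F$ is a function of $n$ "particles" $\xi_i=(k_i,\sigma_i)$. Let $E=\sum_i\sigma_i\omega^\lambda(k_i)$, and let $E^0$ be its value at $\lambda=0$. Put
$$w(k,-)=W(k),\qquad w(k,+)=\widetilde W(k),\qquad\langle F,G\rangle_w=\Big\langle F,\prod_iw(\xi_i)\,G\Big\rangle .$$
Define $w^\lambda$ in the same way from $W^\lambda$. On $\mathcal F_n$ we have $\|F\|_w\le\|F\|\le C^n\|F\|_w$.

### 3.1 The Wick map

Let $\mathrm{Op}$ send $\theta_{\alpha_1}\cdots\theta_{\alpha_n}$ to the antisymmetrized product of the $\phi_{\alpha_i}$. Let $c_2(\alpha,\alpha')=\frac12\rho([\phi_\alpha,\phi_{\alpha'}])$. For $m\ge4$, let $c_m$ be the truncated correlations of $\rho$. Set
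$$K=\sum_{m=2,4,\dots}\frac1{m!}\sum c_m(\alpha_1,\dots,\alpha_m)\,\partial_{\alpha_m}\cdots\partial_{\alpha_1},\qquad {:}F{:}=\mathrm{Op}(e^{-K}F).$$
These definitions make sense for polynomials with summable coefficients. The moment–cumulant formula says that $\rho(\mathrm{Op}\,F)$ is the constant term of $e^KF$. Hence $\rho({:}F{:})$ is the constant term of $F$.

Let $\mathcal WF$ be the vector defined by ${:}F{:}$ in the GNS space of $\rho$. On that space $\tau_t$ induces a unitary group $e^{t\mathcal G}$.

**Lemma 4.** For $F\in\mathcal F_m$ and $G\in\mathcal F_n$,
$$\big|\langle\mathcal WF,\mathcal WG\rangle-\langle F,G\rangle_w\big|\le\lambda\,(C(m+n))^{2(m+n)}\|F\|\|G\| .$$
In particular, $\mathcal W$ extends boundedly to each $\mathcal F_n$.

*Proof.* Introduce Grassmann sources $\eta$, and let $\mathsf k(\eta)=\log\rho(e^{\eta\cdot\phi})$. Then ${:}e^{\eta\cdot\theta}{:}=e^{\eta\cdot\phi-\mathsf k(\eta)}$. The Baker–Campbell–Hausdorff formula gives
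$$\rho\big({:}e^{\eta\cdot\theta}{:}\ {:}e^{\eta'\cdot\theta}{:}\big)=\exp\Big(\mathsf k(\eta+\eta')-\mathsf k(\eta)-\mathsf k(\eta')+\tfrac12[\eta\cdot\phi,\eta'\cdot\phi]\Big).$$
The adjoint of a Wick monomial is the Wick monomial with reversed, barred indices. Thus $\rho({:}F{:}^*\,{:}G{:})$ is a signed sum over those partitions of the $m+n$ indices in which every block meets both $F$ and $G$.

A block of size two contributes $\rho(\phi_\alpha^*\phi_{\alpha'})$. This is the kernel of the multiplier $w^\lambda$, where $0\le w^\lambda\le1$. A block of size $r\ge4$ contributes $c_r$. By (3) and the Schur test, $c_r$ has norm at most $\lambda C^rr!$ as an operator from its $G$-indices to its $F$-indices.

Pairings occur only if $m=n$. They sum to $\langle F,\prod_i w^\lambda(\xi_i)G\rangle$, and $w^\lambda-w=O(\lambda)$ by (4). There are at most $(m+n)^{m+n}$ other partitions. ∎

### 3.2 Vertices

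A *$(p\to q)$ vertex* is an operator $B:\mathcal F_p\to\mathcal F_q$ of the form
$$(BF)(\xi)=\sum_{\sigma'}\int_{\sum k_i'=\sum k_i}B(\xi;\xi')F(\xi'),$$
whose kernel is bounded and vanishes unless $\sum\sigma_i'=\sum\sigma_i$. It is *regular* if its kernel is independent of $\lambda$ and lies in $\mathbb A$ for each choice of signs.

We extend $B$ to $\mathcal F$ as a normal-ordered expression with $q$ factors $\theta$ and $p$ factors $\partial$. With $\mathcal A$ the antisymmetric projection, this means
$$B|_{\mathcal F_n}=\binom np^{1/2}\binom{n-p+q}q^{1/2}\mathcal A\,(B\otimes1).\tag{8}$$

**Lemma 5.** On $\mathcal F$ we have $\mathcal G\mathcal W=\mathcal W\mathsf G$, where
$$\mathsf G=iE+\lambda(A_++A_0+A_-)+\lambda^2Z .$$
The terms are as follows.

1. $A_+$ is the regular $(1\to3)$ vertex $A_+\theta_{x,\sigma}=i\sigma\sum_yV(x-y)\theta_{y,+}\theta_{y,-}\theta_{x,\sigma}$.
2. $A_-$ is the regular $(3\to1)$ vertex $-A_+^*M$, where $M=\prod_{i=1}^3w(\xi_i)+\prod_{i=1}^3(1-w(\xi_i))$.
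3. $A_0$ is a $(2\to2)$ vertex of the form $A_0'\circ\big(w^\lambda(\xi_1)+w^\lambda(\xi_2)-1\big)$, with $A_0'$ regular.
4. $Z$ is a sum over $p\ge3$ and $q\in\{1,2\}$ of $(p\to q)$ vertices with kernels bounded by $(Cp)^p$.

*Proof.* Let $F$ have finitely many terms. Under $\mathrm{Op}$, left multiplication by $\phi_\alpha$ becomes $\theta_\alpha+\frac12\partial_{\bar\alpha}$. Right multiplication becomes $(-1)^{\deg F}(\theta_\alpha-\frac12\partial_{\bar\alpha})$.

The symbol of $H$ is a quadratic polynomial plus $\lambda$ times
$$\tfrac12\sum V(x-y)\theta_{x,+}\theta_{x,-}\theta_{y,+}\theta_{y,-}=\tfrac1{4!}\sum v_{1234}\,\theta_1\theta_2\theta_3\theta_4 .$$
Here $v$ is antisymmetric, and $1,\dots,4$ abbreviate indices in $\mathbb X$. Subtracting right from left multiplication shows that $i[H,\cdot]$ acts on symbols as a one-body operator plus
$$\frac{i\lambda}6\sum v_{1234}\Big(\theta_1\theta_2\theta_3\partial_{\bar4}+\tfrac14\theta_1\partial_{\bar2}\partial_{\bar3}\partial_{\bar4}\Big).$$

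We obtain $\mathsf G$ by conjugating with $e^K$. This fixes $\partial_\alpha$ and replaces $\theta_\alpha$ by $\theta_\alpha+K_\alpha$, where $K_\alpha=[K,\theta_\alpha]$. Put $K_{\alpha\alpha'}=\{K_\alpha,\theta_{\alpha'}\}$, and move all factors $\theta$ to the left.

The terms with no factor $\theta$ sum to zero. Indeed, their coefficients are the constant terms of $\mathsf GF$ for monomials $F$, and these equal $\rho(i[H,{:}F{:}])=0$ by stationarity. What remains is a one-body operator plus
$$\frac{i\lambda}6\sum v_{1234}\Big(\theta_1\theta_2\theta_3+3\theta_1\theta_2K_3+3\theta_1K_2K_3+3\theta_1K_{23}+\tfrac14\theta_1\partial_{\bar2}\partial_{\bar3}\Big)\partial_{\bar4}.\tag{9}$$

First keep only $c_2$ in $K$. Then $K_\alpha=\sum_{\alpha'}\mathsf m(\bar\alpha,\alpha')\partial_{\alpha'}$, where $\mathsf m$ is the multiplier $w^\lambda-\frac12$.

- The first term of (9) is $\lambda A_+$.
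- The second term is $\lambda A_0$. By antisymmetry, $\mathsf m$ may be averaged over the two incoming particles, which gives the stated form.
- The fourth term is one-body. The total one-body part is determined by its action in degree one. Since
$$a_y^*a_ya_x={:}\theta_{y,+}\theta_{y,-}\theta_{x,-}{:}+\rho(a_y^*a_y)a_x-\rho(a_y^*a_x)a_y,$$
the equation of motion identifies it as $iE$.
- Self-adjointness of $H$ gives $\overline{v_{1234}}=v_{\bar4\bar3\bar2\bar1}$. Hence $\frac i6\sum v_{1234}\theta_1\partial_{\bar2}\partial_{\bar3}\partial_{\bar4}=-A_+^*$. The third and fifth terms therefore give the vertex $-\lambda A_+^*(\frac14+\mathsf m_1\mathsf m_2+\mathsf m_1\mathsf m_3+\mathsf m_2\mathsf m_3)$. The bracket equals $\prod(\frac12+\mathsf m_i)+\prod(\frac12-\mathsf m_i)=M+O(\lambda)$.

We put this last $O(\lambda)$ correction into $\lambda^2Z$, together with all terms of (9) that contain some $c_m$ with $m\ge4$. Such terms have at least three derivatives and at most two cumulants, and each cumulant is attached to $v$. Since $v$ is summable up to translations, (3) gives the bound in item 4.

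Finally, $\mathcal W$ and $\mathsf G$ are bounded on each $\mathcal F_n$, and $\mathcal G$ is closed. So the identity extends to all of $\mathcal F$. ∎

### 3.3 Damping and detailed balance

For a regular $(3\to1)$ vertex $B$ define
$$\mu_B(\xi)=\int_0^\infty ds\sum_{\sigma'}\int_{k_1'+k_2'+k_3'=k}B(\xi;\xi')\,e^{is(E^0(\xi')-E^0(\xi))}A_+(\xi';\xi).$$
This is continuous by (5). Put $\nu(\xi)=-\mu_{A_-}(\xi)$. Then
$$\operatorname{Re}\nu(\xi)=\pi\sum_{\sigma'}\int\delta\big(E^0(\xi')-E^0(\xi)\big)\,M(\xi')\,|A_+(\xi';\xi)|^2\ge0 .$$

Let $\bar\vartheta(k)=\sum_xe^{ik\cdot x}\theta_{x,+}$ and $\vartheta(k)=\sum_xe^{-ik\cdot x}\theta_{x,-}$. Integrating over $k_1+k_2=k_3+k_4$ with the momentum on the left fixed, we have
$$A_+\vartheta_1=-\frac i2\int U\,\bar\vartheta_2\vartheta_3\vartheta_4,\qquad A_+\bar\vartheta_4=\frac i2\int U\,\bar\vartheta_1\bar\vartheta_2\vartheta_3 .\tag{10}$$
Since $U$ is antisymmetric in $k_3,k_4$ and (1) is even, $\nu(k,-)$ equals the rate (1).

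The adjoint of $A_+$ for $\langle\cdot,\cdot\rangle_w$ is the regular vertex $A^\dagger=w^{-1}A_+^*w^{\otimes3}$. Since $(1-w)/w=e^{-\beta\sigma\omega}$, on the shell $E^0(\xi')=E^0(\xi)$ we have
$$M(\xi')=w^{\otimes3}(\xi')\big(1+e^{-\beta E^0(\xi)}\big)=w^{\otimes3}(\xi')/w(\xi).$$
This gives the detailed balance identity
$$\operatorname{Re}\mu_{A^\dagger}=\operatorname{Re}\nu .\tag{11}$$

## 4. The branching ansatz

### 4.1 Definitions

Let
$$N=\Big\lfloor\frac{a_0|\log\lambda|}{\log|\log\lambda|}\Big\rfloor,\qquad\text{so that}\quad N^N=\lambda^{-a_0+o(1)} .$$
We write $X\preceq X'$ if $X\le N^{cN}X'$ for all sufficiently small $\lambda$, where $c$ is a numerical constant that depends on no parameter. Only finitely many such constants occur below. We fix $a_0\in(0,1)$ so small that $N^{cN}\le\lambda^{-\gamma/6}$ for all of them. Put
$$b=16/a_0,\qquad\bar\nu=1+\|\nu\|_\infty,\qquad\zeta_0=4\bar\nu(2b+4),\qquad\kappa_j=\begin{cases}0,&j\le N,\\ N^b,&N<j\le2N.\end{cases}$$

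Fix $\zeta\ge\zeta_0$ and $\epsilon\in(0,1]$. Choose $\nu^\epsilon(\xi)$, a trigonometric polynomial in $k$ for each sign, such that
$$|\nu^\epsilon-\nu|\le\epsilon,\qquad\operatorname{Re}\nu^\epsilon\ge\operatorname{Re}\nu\ge0 .$$
Write $\Sigma=\sum_i\nu(\xi_i)$, $\Sigma^\epsilon=\sum_i\nu^\epsilon(\xi_i)$ and $\Sigma_I^\epsilon=\sum_{i\in I}\nu^\epsilon(\xi_i)$. The $k$-derivatives of $e^{-s\nu^\epsilon}$ grow at most polynomially in $s$, so
$$\|e^{-s\Sigma_I^\epsilon}\|_{\mathbb A}\le Ce^{s}\qquad(|I|=3,\ s\ge0).\tag{12}$$
From now on, constants $C$ may depend on $\zeta$ and $\epsilon$, but not on $\lambda$ or on the number of particles. Constants $C_*$ are also independent of $\epsilon$. We always take $\lambda$ sufficiently small.

A *root* is a $\lambda$-dependent pair $h\in\mathcal F_{n_0}$, $E_0\in\mathbb R$ of one of two types.

- **(R1)** $n_0=1$, $\|h\|=1$, and $|E-E_0|\le\lambda^3$ on the support of $h$.
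- **(R2)** $n_0=2$, $E_0=0$, and $h=\sum h(x,y)\theta_{x,+}\theta_{y,-}$ with $\hat h(k_1,k_2)=g(k_1+k_2)f(k_1)$. Here $\|g\|_2\le1$, and $f$ is a fixed trigonometric polynomial, on which constants may depend.

Put $z=\lambda^2\zeta+iE_0$ and define
$$D_j=z-iE+\lambda^2(\kappa_j+\Sigma^\epsilon),\qquad u_0=h,\qquad u_j=\lambda D_j^{-1}A_+u_{j-1}\quad(1\le j\le2N).\tag{13}$$
Thus $u_j$ has $n_j=n_0+2j$ particles.

We have $\operatorname{Re}D_j\ge\lambda^2(\zeta+\kappa_j)$, and $|\Sigma^\epsilon|\le\bar\nu n$ on $n$ particles. Hence
$$|D_j|^{-1}\le\frac{C_*n}{|E-E_0|+\lambda^2(\zeta+\kappa_j)}\le C_*nR(E-E_0).\tag{14}$$
By (6), uniformly in $q$ and in the other variables,
$$\int_{k_1+k_2+k_3=q}\lambda^2|D_j|^{-2}\le\frac{C_*n^2}{\zeta+\kappa_j}.\tag{15}$$
One branching changes the weight $\prod_iw(\xi_i)$ by a bounded factor. So (8) and (15) give
$$\|u_j\|_w\le C_*n_j^3(\zeta+\kappa_j)^{-1/2}\|u_{j-1}\|_w .\tag{16}$$

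### 4.2 Particles rarely meet again

Let $f$ be a function of $n\ge3$ momenta, with fixed signs. For a set $I$ of particles, let $T_If$ be the average of $f$ over the fibre $\sum_{i\in I}k_i=q$. It is a function of $q$ and of the other momenta. In position space, $T_I$ puts the particles of $I$ on the same site.

With $L^2$ norms throughout, and $\chi$ a function of $k_I=(k_i)_{i\in I}$, define
$$S_2(f)=\max_{|I|=2}\big\|Y(q)^\gamma\,T_I|f|\big\|,\qquad S_3(f)=\max_{|I|=3}\ \sup_{r\ge0}\ \sup_{\|\chi\|_{\mathbb A}\le1}\frac{\|T_I(\chi e^{irE_I}f)\|}{e^{\lambda^2r}(\langle r\rangle^{-\gamma}+\lambda^{2\gamma})},$$
$$S(f)=\lambda\|f\|+S_2(f)+S_3(f).$$
For functions of $(\xi_1,\dots,\xi_n)$, take the maximum over the signs. These seminorms are invariant under permutations of the particles.

**Lemma 6.** Let $f=f(k_0,k_4,\dots,k_{n+2})$ with $n\ge3$. Let $J=\{1,2,3\}$, $\|\chi_0\|_{\mathbb A}\le1$, $D=D_j$, and
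$$f'=\lambda D^{-1}\chi_0(k_J)\,f(k_1+k_2+k_3,k_4,\dots,k_{n+2}).$$
Then $S(f')\le Cn\Lambda S(f)$. Moreover, for every triple $I\ne J$, every $r\ge0$ and every $\chi(k_I)$ with $\|\chi\|_{\mathbb A}\le1$,
$$\|T_I(\chi e^{irE_I}f')\|\le Cn\Lambda\,\lambda^{2\gamma}e^{\lambda^2r}S(f).\tag{17}$$

*Proof.* By (15), $\|f'\|\le Cn\|f\|$. By (14), $|f'|\le Cn\lambda R(E-E_0)|f|$. We go through the possible positions of $I$, up to relabelling. In each case we hold the momenta outside $I\cup J$ fixed, omit them from the notation, and integrate over them at the end. We do the same with the total momentum $Q$ of $I\cup J$ whenever it appears.

*Case 2a: $I=\{1,2\}$.* Here $T_I|f'|\le Cn\lambda Y(q)|f(q+k_3)|$. Hence $\|Y^\gamma T_I|f'|\|\le Cn\lambda\Lambda\|f\|$.

*Case 2b: $I=\{1,4\}$.* Use the variables $q=k_1+k_4$, $k_2$ and $k_4$. Then $k_2+k_3=Q-q$ and $k_0=Q-k_4$. By Cauchy–Schwarz in $k_4$,
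$$(T_I|f'|)^2\le(Cn\lambda)^2\,Y(q)\int R(E-E_0)\,|f(Q-k_4,k_4)|^2dk_4 .$$
The integral of $R$ over $k_2$ is at most $Y(Q-q)$. By Hölder's inequality, $\int Y(q)^{1+2\gamma}Y(Q-q)dq\le\Lambda^2$. Again $\|Y^\gamma T_I|f'|\|\le Cn\lambda\Lambda\|f\|$.

*Case 2c: $I=\{4,5\}$.* Take the $L^2$ norm over $k_1+k_2+k_3=k_0$ inside $T_I$, by Minkowski's inequality, and use (15). This gives $\|Y^\gamma T_I|f'|\|\le CnS_2(f)$.

*Case 3a: $I=J$.* Write $D^{-1}=\int_0^\infty e^{-sD}ds$. By (5) and (12),
$$|T_J(\chi e^{irE_J}f')|\le C\lambda|f|\,e^{\lambda^2r}\int_0^\infty e^{-\lambda^2(\zeta-2)s}\langle r+s\rangle^{-1-\gamma}ds\le C\lambda|f|\,e^{\lambda^2r}\langle r\rangle^{-\gamma}.$$

*Case 3b: $I=\{1,2,4\}$.* Integrate first over $k_1$ at fixed $k_3,k_4$:
$$T_I|f'|\le Cn\lambda\int Y(Q-k_3-k_4)\,|f(Q-k_4,k_4)|\,dk_4 .$$
The $L^2(dk_3)$ norm of the right side is at most $Cn\lambda\|Y\|_2\,T_{\{0,4\}}|f|(Q)$. Thus $\|T_I|f'|\|\le Cn\lambda\Lambda S_2(f)$.

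*Case 3c: $I=\{1,4,5\}$.* Put $p=k_4+k_5$ and $m=k_2+k_3$. Then $k_0=Q-p$ and $k_1=Q-p-m$. Expand the square, using a second copy $k_4',k_5'$ with sum $p'$:
$$\int(T_I|f'|)^2dk_2dk_3\le(Cn\lambda)^2\int|f(Q-p,k_4,k_5)|\,|f(Q-p',k_4',k_5')|\Big(\int R(y)R(y')\,dk_2dk_3\Big).$$
Here $y$ and $y'$ are the two values of $E-E_0$. Their difference is
$$y-y'=\sigma_1\big(\omega^\lambda(Q-p-m)-\omega^\lambda(Q-p'-m)\big)+\text{terms independent of }k_2,k_3 .$$
Since $1/R$ is even and subadditive, $R(y)R(y')\le R(y-y')(R(y)+R(y'))$. Integrate over $k_2$ at fixed $m$. Then use Cauchy–Schwarz in $m$ and $R^2\le\lambda^{-2}R$:
$$\int R(y)R(y')\,dk_2dk_3\le2\int Y(m)R(y-y')\,dm\le2\lambda^{-1}\|Y\|_2\,Y(p'-p)^{1/2}.$$
This bound depends only on $p'-p$. What remains is a convolution form in $p\mapsto T_{\{4,5\}}|f|(Q-p,p)$. Young's inequality gives $\|T_I|f'|\|\le Cn\lambda^{1/2}\Lambda S_2(f)$.

*Case 3d: $I=\{4,5,6\}$.* We have
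$$T_I(\chi e^{irE_I}f')=\lambda\chi_0\int_0^\infty e^{s(iE_J-\lambda^2\Sigma_J^\epsilon)}G_s\,ds .$$
Here $G_s$ is $T_I\big(\chi e^{-\lambda^2s\Sigma_I^\epsilon}e^{i(r+s)E_I}f\big)$ times a factor of modulus at most $e^{-\lambda^2\zeta s}$. It depends on $k_J$ only through $k_0$. By (12),
$$\|G_s\|\le Ce^{\lambda^2r}e^{-\lambda^2(\zeta-2)s}\big(s^{-\gamma}+\lambda^{2\gamma}\big)S_3(f).$$
Square, bound $|\chi_0|$ by $1$, and integrate over $k_1+k_2+k_3=k_0$. By (5) and (12), the resulting kernel in $(s,s')$ is at most $C\langle s-s'\rangle^{-1-\gamma}e^{2\lambda^2(s+s')}$. The Schur test gives
$$\|T_I(\chi e^{irE_I}f')\|^2\le C\lambda^2\int_0^\infty e^{4\lambda^2s}\|G_s\|^2ds\le Ce^{2\lambda^2r}\lambda^{4\gamma}S_3(f)^2,$$
since $\zeta\ge5$.

Cases 3b–3d prove (17), because $2\gamma\le\frac12$. Together, all the cases give the bound on $S(f')$. ∎

For either type of root, each sign component of $A_+h$ is an $L^2$ function of the total momentum times a fixed function in $\mathbb A$. The estimates in Cases 2a and 3a are pointwise in the momenta outside $J$. They therefore apply to $u_1$ with any triple $J\supset I$, and give $S(u_1)\le C\Lambda\lambda$.

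For $j\ge1$, Lemma 6 with (7) and (8) gives $S(u_{j+1})\le Cn_j^3\Lambda S(u_j)\le N^7S(u_j)$. Therefore, for $1\le j\le2N$,
$$S(u_j)\preceq\lambda,\qquad\|u_j\|\preceq1,\qquad\|(E-E_0)u_j\|\preceq\lambda .\tag{18}$$
The last bound follows from (13) and (14).

### 4.3 Recombination produces the damping

**Lemma 7.** Let $B$ be a regular $(3\to1)$ vertex. For $1\le j<2N$, and also for $j=0$ in case (R1),
$$\Big\|\lambda^{-1}Bu_{j+1}-\sum_i\mu_B(\xi_i)\,u_j\Big\|\preceq\lambda^{\gamma/3}.$$

*Proof.* Let $n=n_j$ and $f'=\lambda D_{j+1}^{-1}(A_+\otimes1)u_j$. This function is antisymmetric in its first three variables and in its last $n-1$ variables. By (8),
$$Bu_{j+1}=n\,\mathcal A\sum_{|I|=3}\pm B_If' .$$
Here $B_I$ applies $B$ to the particles in $I$, and the sign is $+$ for $I=J=\{1,2,3\}$. By (17) and (18), the terms with $I\ne J$ have total norm $\preceq\lambda^{1+2\gamma}$. There are no such terms if $n=1$.

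The remaining term is $B_Jf'=\lambda\mu\,u_j$, where
$$\mu(\xi_1,\dots,\xi_n)=\int_0^\infty ds\sum_{\sigma'}\int B(\xi_1;\xi')\,e^{-sD_{j+1}(\xi',\xi_2,\dots,\xi_n)}A_+(\xi';\xi_1).$$
We compare $\mu$ with $\mu_B(\xi_1)$. By (5) and (12), both $s$-integrands are $O(\langle s\rangle^{-1-\gamma})$. The two exponents have nonpositive real parts. They differ by at most $Cs\Delta$, where $\Delta=\lambda+|E(\xi_1,\dots,\xi_n)-E_0|$. Hence
$$|\mu-\mu_B(\xi_1)|\le C\int_0^\infty\min\big(\langle s\rangle^{-1-\gamma},s\Delta\big)ds\le C\Delta^{\gamma/3}.$$
By Hölder's inequality and (18), or (R1) if $j=0$, we have $\|\Delta^{\gamma/3}u_j\|\preceq\lambda^{\gamma/3}$. Finally, $n\mathcal A(\mu_B(\xi_1)u_j)=\sum_i\mu_B(\xi_i)u_j$. ∎

### 4.4 Decay in the generation number

The next lemma is the step that removes the short-time restriction.

**Lemma 8.** For $1\le j\le N$ we have $\|u_j\|_w\le C_*j^{-b-2}$. For $N<j\le2N$ we have $\|u_j\|_w\le N^{-b/4}\|u_{j-1}\|_w$. In particular, $\|u_{2N}\|_w\le\lambda^3$.

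*Proof.* For $j\geq1$ put
$$x_j=\|u_j\|_w^2,\qquad y_j=\langle u_j,\operatorname{Re}\Sigma^\epsilon\,u_j\rangle_w .$$
Then $0\le y_j\le4\bar\nu jx_j$, and $x_1\le C_*$ by (16). For $1\le j<N$, (13) gives
$$\zeta x_{j+1}+y_{j+1}=\lambda^{-2}\operatorname{Re}\langle u_{j+1},D_{j+1}u_{j+1}\rangle_w=\operatorname{Re}\langle\lambda^{-1}A^\dagger u_{j+1},u_j\rangle_w .$$
Apply Lemma 7 with $B=A^\dagger$. By (11), (18) and $\operatorname{Re}\nu\le\operatorname{Re}\nu^\epsilon$,
$$\zeta x_{j+1}+y_{j+1}\le y_j+\lambda^{\gamma/6}.\tag{19}$$

Let $p=2b+4$. Since $\zeta\ge4\bar\nu p$, (19) implies $(1+\frac p{j+1})y_{j+1}\le y_j+\lambda^{\gamma/6}$. Iterating gives
$$y_j\le C_*j^{-p}+N\lambda^{\gamma/6}\le C_*j^{-p}\qquad(1\le j\le N).$$
Inserting this into (19) gives $x_j\le C_*j^{-p}$ for $j\le N$.

For $j>N$, the factor in (16) is at most $N^{4-b/2}\le N^{-b/4}$. The last claim follows because $N^{-bN/4}=\lambda^{4+o(1)}$. ∎

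## 5. The resolvent

**Proposition 9.** Let $(h,E_0)$ be a root, let $\zeta\ge\zeta_0$, and put
$$\psi=\lambda^{-2}(z-iE-\lambda A_0)h-A_-D_1^{-1}A_+h\in\mathcal F_{n_0}.$$
For any family $h'\in\mathcal F_{n_0}$ with $\|h'\|\le1$,
$$\limsup_{\lambda\to0}\Big|\big\langle\mathcal Wh',\lambda^2(z-\mathcal G)^{-1}\mathcal W\psi\big\rangle-\langle h',h\rangle_w\Big|\le C_*\epsilon .$$

*Proof.* All vectors below have at most $4N+4$ particles. For such vectors Lemma 4 gives
$$|\langle\mathcal WF,\mathcal WG\rangle-\langle F,G\rangle_w|\preceq\lambda\|F\|\|G\|,\qquad\|\mathcal WF\|\le2\|F\|_w .\tag{20}$$

Let $u=\sum_{j=1}^{2N}u_j$. To cancel the scattering term $\lambda A_0u$ we add the corrector
$$u^\flat=\lambda\big(\lambda+iE_0-iE\big)^{-1}A_0u .$$
The kernel of $A_0$ is bounded, so $|(A_0\otimes1)u_j|\le C\sum_{\sigma_1,\sigma_2}T_{\{1,2\}}|u_j|$. Integration over the outgoing pair gives
$$\int_{k_1+k_2=q}\frac{\lambda^2}{\lambda^2+(E-E_0)^2}\le\min\big(1,2\lambda Y(q)\big)\le(2\lambda Y(q))^{2\gamma}.$$
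By (18), $\|u^\flat\|\preceq\lambda^\gamma\max_jS_2(u_j)\preceq\lambda^{1+\gamma}$.

Both $A_-$ and $Z$ annihilate $h$. Lemma 5 and (13) give the exact identity
$$(z-\mathsf G)(h+u+u^\flat)=\lambda^2(\psi+\mathcal E_1+\dots+\mathcal E_6),\tag{21}$$
where
$$\begin{aligned}
\mathcal E_1&=\sum_{j=1}^{2N-1}(\Sigma-\Sigma^\epsilon)u_j, &\mathcal E_2&=-\sum_{j=N+1}^{2N}N^bu_j,\\
\mathcal E_3&=-\sum_{j=1}^{2N-1}\big(\lambda^{-1}A_-u_{j+1}+\Sigma u_j\big),\qquad&\mathcal E_4&=-\Sigma^\epsilon u_{2N}-\lambda^{-1}A_+u_{2N},\\
\mathcal E_5&=-Zu,&\mathcal E_6&=\lambda^{-2}(\lambda^2\zeta-\lambda+iE-\mathsf G)u^\flat .
\end{aligned}$$

We bound these terms in turn.

- Lemma 8 gives $\|\mathcal E_1\|_w\le\epsilon\sum_jn_j\|u_j\|_w\le C_*\epsilon$. It also gives $\|\mathcal E_2\|_w\le C_*/N$ and $\|\mathcal E_4\|\preceq\lambda^2$.
- Lemma 7 with $B=A_-$ gives $\|\mathcal E_3\|\preceq\lambda^{\gamma/3}$.
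- If $I$ contains the pair $I'$, then $\|T_I|f|\|\le\|T_{I'}|f|\|$. Hence $\|\mathcal E_5\|\preceq\max_jS_2(u_j)\preceq\lambda$.
- In these degrees $\mathsf G-iE$ has norm $\preceq\lambda$. Hence $\|\mathcal E_6\|\preceq\lambda^\gamma$.

Apply $(z-\mathcal G)^{-1}\mathcal W$ to (21). Since $\mathcal G$ is skew-adjoint, $\|\lambda^2(z-\mathcal G)^{-1}\|\le1/\zeta$. With (20) we obtain
$$\limsup_{\lambda\to0}\big\|\lambda^2(z-\mathcal G)^{-1}\mathcal W\psi-\mathcal W(h+u+u^\flat)\big\|\le C_*\epsilon .$$
Now take the inner product with $\mathcal Wh'$. The vector $u+u^\flat$ has no component in $\mathcal F_{n_0}$, so (20) finishes the proof. ∎

In both applications we will have $\psi=\psi_0+o(1)$ in $\mathcal F_{n_0}$, with $\psi_0$ independent of $\epsilon$. Letting $\epsilon\to0$ then gives
$$\big\langle\mathcal Wh',\lambda^2(z-\mathcal G)^{-1}\mathcal W\psi_0\big\rangle-\langle h',h\rangle_w\longrightarrow0 .\tag{22}$$

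## 6. Proofs of the theorems

### Proof of Theorem A

Negative times follow from positive times by complex conjugation. Suppose the theorem fails. By compactness and Lemma 2, it then fails in infinite volume along a sequence $\lambda\to0$, with limit states and momenta $k_\lambda\to k_*$. So it suffices to show, for any such sequence, that
$$e^{i\omega^\lambda(k_\lambda)t/\lambda^2}\,\Gamma(k_\lambda,t/\lambda^2)\to W(k_*)e^{-\nu(k_*)t}\quad\text{uniformly on }[0,T].\tag{23}$$

Take $E_0=-\omega^\lambda(k_\lambda)$. Let $h\in\mathcal F_1$ be a unit vector supported on $\sigma=-$ and on a small ball around $k_\lambda$. The function
$$c_\lambda(t)=e^{-iE_0t/\lambda^2}\langle\mathcal Wh,e^{t\mathcal G/\lambda^2}\mathcal Wh\rangle=e^{-iE_0t/\lambda^2}\int|h(k,-)|^2\,\Gamma(k,t/\lambda^2)\,dk$$
is positive definite. Since $\Gamma$ is continuous, we can choose the radius at most $\lambda$ and so small that (R1) holds and $c_\lambda$ is within $\lambda$ of the left side of (23) on $[0,T]$.

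Here $A_0h=0$, and Lemma 7 with $j=0$ gives $\psi=(\zeta+\nu(k_*))h+o(1)$. By (22), for every $\zeta\ge\zeta_0$,
$$\int_0^\infty e^{-\zeta t}c_\lambda(t)\,dt=\big\langle\mathcal Wh,\lambda^2(z-\mathcal G)^{-1}\mathcal Wh\big\rangle\to\frac{W(k_*)}{\zeta+\nu(k_*)} .$$
Also $c_\lambda(0)\to W(k_*)$. Lemma 3 gives (23). ∎

### Proof of Theorem B

For $\varphi\in\mathfrak K$, let $\hat\varphi$ be its Fourier transform in $x$. Define $\iota\varphi=\sum h(x,y)\theta_{x,+}\theta_{y,-}\in\mathcal F_2$ by
$$\hat h(k_1,k_2)=\ell^{d/2}\hat\varphi(\ell P,k_1),\qquad P=k_1+k_2\in[-\pi,\pi)^d .$$
The maps $\iota$ are uniformly bounded. By dominated convergence, $\langle\iota\varphi',\iota\varphi\rangle_w\to\langle\varphi',\varphi\rangle_{\mathfrak K}$. For Schwartz $\varphi$, Poisson summation shows that $\Xi(\varphi)={:}F{:}$ with $\|F-\iota\varphi\|\to0$. By Lemma 4 we may therefore replace $\Xi(\varphi)$ by $\mathcal W\iota\varphi$.

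First let $\varphi(x,k)=\varphi_0(x)f(k)$, where $\hat\varphi_0\in C_c^\infty$, $\|\varphi_0\|_2\le1$, and $f$ is a trigonometric polynomial. Then $h=\iota\varphi$ is a root of type (R2), with $g$ supported in $|P|\le C/\ell\le C\lambda^2$. We claim that
$$\psi=\iota\big((\zeta-\mathsf B)\varphi\big)+o(1).\tag{24}$$

*Transport.* On the support of $h$, $E=\omega^\lambda(k_1)-\omega^\lambda(k_1-P)$. Hence $i\lambda^{-2}Eh=\iota(\varsigma\nabla\omega\cdot\nabla_x\varphi)+o(1)$.

*Mean field.* By (4), the factor in item 3 of Lemma 5 is $W^\lambda(k_1-P)-W^\lambda(k_1)=O(\lambda^2)$. Hence $\lambda^{-1}A_0h\to0$.

*Collisions.* Vertices preserve the total momentum. So the kernel of $A_-D_1^{-1}A_+h$ is $g(P)X_\lambda(k_1,k_2)$. Here $X_\lambda$ is a finite sum of terms $\int_0^\infty T_I(\chi e^{-sD_1})ds$, with $|I|=3$ and $\chi\in\mathbb A$ a fixed function of four momenta.

By (5), (12) and dominated convergence, $X_\lambda$ converges uniformly to a continuous function $X_0$, obtained by replacing $e^{-sD_1}$ with $e^{isE^0}$. Since $P\to0$ on the support of $g$, it remains to compute $X_0(k,-k)$.

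On the fibre $P=0$, the function $f$ represents $\int f\,\bar\vartheta\vartheta$. A $(1\to3)$ vertex acts as a derivation, and $-A_-^*$ is the extension of the vertex $MA_+$. By (10), for any trigonometric polynomial $f'$,
$$A_+f=-\frac i4\int U\,(f_1+f_2-f_3-f_4)\,\bar\vartheta_1\bar\vartheta_2\vartheta_3\vartheta_4,$$
$$-A_-^*f'=-\frac i4\int U\,(M_1f_1'+M_2f_2'-M_3f_3'-M_4f_4')\,\bar\vartheta_1\bar\vartheta_2\vartheta_3\vartheta_4 .$$
Here $M_i$ is $M$ evaluated on the three particles other than $i$. This agrees with the definition of $M_1$ in §1.1. Thus
$$\int\overline{f'(k)}X_0(k,-k)\,dk=-\lim_{\eta\downarrow0}\frac14\int U^2\,\frac{\overline{(M_1f_1'+M_2f_2'-M_3f_3'-M_4f_4')}\,(f_1+f_2-f_3-f_4)}{\eta-i\Omega}.$$
The exchange $(k_1,k_2)\leftrightarrow(k_3,k_4)$ preserves $U^2$ and the numerator, and it reverses $\Omega$. So $(\eta-i\Omega)^{-1}$ may be replaced by its real part, which tends to $\pi\delta(\Omega)$. By symmetry, the four terms containing $f'$ then contribute equally. Comparing with (2) gives $X_0(k,-k)=-\mathsf Lf(k)$. This proves (24).

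Put $\varphi_1=(\zeta-\mathsf B)\varphi$. By (22) and (24), for all $\varphi'\in\mathfrak K$ and $\zeta\ge\zeta_0$,
$$\big\langle\mathcal W\iota\varphi',\lambda^2(\lambda^2\zeta-\mathcal G)^{-1}\mathcal W\iota\varphi_1\big\rangle\to\big\langle\varphi',(\zeta-\mathsf B)^{-1}\varphi_1\big\rangle_{\mathfrak K}.\tag{25}$$
The products $\varphi_0f$ span a core for $\nabla\omega\cdot\nabla_x$. Since $\mathsf L$ is bounded, they also span a core for $\mathsf B$. The vectors $\varphi_1$ therefore span a dense subspace of $\mathfrak K$. By uniform boundedness, (25) holds for all $\varphi_1\in\mathfrak K$.

Now apply Lemma 3 to $c_\lambda(t)=\langle\mathcal W\iota\varphi_1,e^{t\mathcal G/\lambda^2}\mathcal W\iota\varphi_1\rangle$ and $c(t)=\langle\varphi_1,e^{t\mathsf B}\varphi_1\rangle_{\mathfrak K}$. Polarization completes the proof. ∎

## 7. Proof of Proposition 1

**(b)** Assumption (DR2) of [MNST] is the first bound in (D), for all $t$. Assumption (DR3) states that
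$$|\Phi_t^\pm(q)|\le C\langle t\rangle^{-1}/\operatorname{dist}(q,M^{\rm sing}),$$
where $M^{\rm sing}$ is a finite union of closed smooth curves. Both bounds pass from $\omega_L^\lambda$ to $\omega^\lambda$. The inverse distance lies in $L^p$ for $p<d-1$. For $d\ge4$ this includes $p=2+2\gamma$.

**(a)** We show that
$$\|p_t\|_4\le Ct^{-d/4}(\log t)^d\qquad(2\le t\le\lambda^{-5/2}).\tag{26}$$
This suffices. Indeed, for $d\ge3$ it gives $\|p_t\|_4^2\le C\langle t\rangle^{-5/4}$. We also have $\|p_t\|_3^3\le\|p_t\|_4^2$, $\|\Phi_t^\pm\|_2=\|p_t\|_4^2$ and $|\Phi_t^\pm|\le1$. These imply (D) with $\gamma=\frac18$.

Take a smooth dyadic partition of unity on the circle around the zeros of $\cos k$, with $O(\log t)$ pieces. Each piece $\chi$ has a scale $\varepsilon\in[t^{-1/3},1]$ and satisfies $|\chi^{(m)}|\le C_m\varepsilon^{-m}$. It is supported in an arc of length at most $C\varepsilon$ on which $|\cos k|\le C\varepsilon$. Each piece is either *central*, with $\varepsilon=t^{-1/3}$, or *outer*, with $|\cos k|\ge c\varepsilon$ on its arc.

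Products of these pieces split $p_t$ into $O((\log t)^d)$ terms $p^\chi$. Each satisfies $\|p^\chi\|_2^2\le C\prod_j\varepsilon_j$.

In the integral defining $p^\chi(x)$, substitute $k_j=(t\varepsilon_j)^{-1/2}y_j$, and put $\Psi(y)=k\cdot x-t\omega^\lambda(k)$. Since $\varepsilon_j\ge t^{-1/3}$, the derivatives of the amplitude are uniformly bounded. So are the derivatives of $\Psi$ of order at least two, and
$$\nabla^2\Psi=-\operatorname{diag}(\varepsilon_j^{-1}\cos k_j)+O(\lambda t^{1/3}),\qquad\lambda t^{1/3}\le\lambda^{1/6}.$$
Integrate by parts $d+1$ times with the operator $(1+|\nabla\Psi|^2)^{-1}(1-i\nabla\Psi\cdot\nabla)$. This gives
$$|p^\chi(x)|\le C\prod_j(t\varepsilon_j)^{-1/2}\int\langle\nabla\Psi(y)\rangle^{-d-1}dy,$$
where the integral is over the rescaled product of arcs.

The central variables range over intervals of bounded length. Fix them, and consider the gradient of $\Psi$ in the outer variables. After changing the signs of some components, this map is uniformly strongly monotone for small $\lambda$. It is therefore injective, with Jacobian bounded below. So the last integral is bounded, uniformly in $x$.

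It follows that $\|p^\chi\|_4^4\le\|p^\chi\|_2^2\|p^\chi\|_\infty^2\le Ct^{-d}$. Summing over the pieces gives (26). ∎
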